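\documentclass[reqno]{amsart}
\usepackage{mathtools,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{tikz-cd}
\usepackage{hyperref}

\newtheorem*{thm*}{Theorem}
\newtheorem{thmX}{Theorem}
\renewcommand{\thethmX}{\Alph{thmX}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\newcommand\SH{\mathbf{SH}^{\mathrm{an}}}
\newcommand\Rig{\mathbf{RigSH}}
\newcommand\dbl{\mathrm{dbl}}
\newcommand\et{\mathrm{\acute et}}
\newcommand\rig{\mathrm{rig}}
\newcommand\aff{\mathbb A}
\newcommand\proj{\mathbb P}
\newcommand\Gm{\mathbb G_m}
\newcommand\D{\mathbb D}
\newcommand\cD{\overline{\mathbb D}}
\newcommand\BB{\mathbb B}
\newcommand\Sph{\mathbb S}
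\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\F{\mathbb F}
\newcommand\cA{\mathcal A}
\newcommand\cE{\mathcal E}
\newcommand\cG{\mathcal G}
\newcommand\cK{\mathcal K}
\newcommand\cO{\mathcal O}
\newcommand\mm{\mathfrak m}
\DeclareMathOperator\Shv{Shv}
\DeclareMathOperator\Mod{Mod}
\DeclareMathOperator\Perf{Perf}
\DeclareMathOperator\End{End}
\DeclareMathOperator\map{map}
\DeclareMathOperator\iHom{\underline{Hom}}
\DeclareMathOperator\fib{fib}
\DeclareMathOperator\cofib{cofib}
\DeclareMathOperator\St{St}
\DeclareMathOperator\ev{ev}
\DeclareMathOperator\coev{coev}

\title[A Gluing Theorem for $p$-adic Analytic Motives]{A Gluing Theorem for the Motivic Homotopy Theory of $p$-adic Analytic Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the dualizable objects of the \'etale stable motivic homotopy category of $p$-adic analytic manifolds, defined as in complex geometry by contracting the affine line. Each is glued from a rigid analytic motive and a finite $p$-complete spectrum along an isomorphism over Fontaine's ring $B_e=B_{\mathrm{crys}}^{\varphi=1}$. This ring does not enter the definition: it is the endomorphism ring of the $p$-complete sphere with $p$ inverted. We also show that inverting $p$ makes the open disc contractible and recovers Ayoub's rigid analytic motives.
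\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $C$ be a complete algebraically closed extension of $\Q_p$. Analytic spaces over $C$ have two kinds of cohomology. Theories of the first kind, such as $\ell$-adic and overconvergent de Rham cohomology, vanish on discs in positive degrees and factor through Ayoub's rigid analytic motives \cite{Ayo15}. The basic theory of the second kind is $p$-adic \'etale cohomology, which is very large on a disc. The two kinds are linked by $p$-adic Hodge theory, for instance through the following consequence of \cite{Sch13}:

\begin{thm*}[$p$-adic comparison theorem]
If $X$ is proper and smooth over $C$, then $R\Gamma_\et(X,\Z_p)$ is perfect, and
\[ R\Gamma_\et(X,\Z_p)\otimes_{\Z_p}B_e\longrightarrow R\Gamma(X,\BB_e) \]
is an equivalence, where $\BB_e$ is the period sheaf attached to $B_e=B_{\mathrm{crys}}^{\varphi=1}$.
\end{thm*}

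A motivic homotopy theory that sees both kinds cannot contract the disc. We therefore follow the definition used for complex analytic stacks in \cite{Mag26}, and contract only the affine line. Let $\SH$ be the category of $\aff^1$-invariant $\proj^1$-spectra of \'etale hypersheaves on smooth Berkovich spaces over $C$. Let $\Rig$ be Ayoub's \'etale stable homotopy category over $C$, with $p$ inverted. Our main result says that an isomorphism over $B_e$ is exactly the information needed to assemble an analytic motive from its two kinds of invariants:

\begin{thmX}[Gluing theorem]\label{thmX:main}
There is a Cartesian square of symmetric monoidal categories
\[
\begin{tikzcd}
(\SH)^\dbl\ar[r]\ar[d]&\Rig^\dbl\ar[d,"\rho"]\\
\Perf(\Sph_p)\ar[r,"-\otimes B_e"']&\Perf(B_e),
\end{tikzcd}
\]
where $\dbl$ denotes dualizable objects and $\Sph_p$ is the $p$-complete sphere. Every proper smooth $X$ defines a dualizable object. Its components are the rigid motive of $X$, the dual of its $p$-adic \'etale stable cohomotopy, and the dual of the comparison map above.
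\end{thmX}

This resembles Fargues' description of shtukas with one leg \cite[Lecture 14]{SW20}, with a motive in place of a vector bundle on the Fargues--Fontaine curve. It rests on the following result, which needs no finiteness hypothesis. Write $\hat1$ for the $p$-completion of the unit of $\SH$.

\begin{thmX}\label{thmX:B}\hfill
\begin{enumerate}
\item The open disc is contractible in $\SH[1/p]$, and $\SH[1/p]\simeq\Rig$.
\item The algebra $\hat1[1/p]$ represents $R\Gamma(-,\BB_e)$. Its endomorphism ring is $B_e$, and its category of modules is the derived category $D(B_e)$.
\end{enumerate}
\end{thmX}

Part (2) is a universal property of Fontaine's ring. Any theory in $\SH$ on which $p$ is invertible and $p$-adic \'etale cohomology acts is $\BB_e$-cohomology with coefficients in a complex of $B_e$-modules.

The closest earlier work is the following:
\begin{enumerate}
\item Ayoub constructed the Betti realization using complex analytic motives \cite{Ayo10}. Magen proved the localization theorem for complex analytic stacks with finite stabilizers, with the affine line as the interval \cite{Mag26}.

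\item Rigid analytic motives are developed in \cite{Ayo15,AGV22}, with overconvergent variants in \cite{Vez18,Sch24}. All of these contract a disc by definition. We borrow from \cite{Sch24} the use of $\Gm$ modulo principal units.

\item Dahlhausen and Yaylali \cite{DY} contract the affine line on the site of all smooth rigid spaces. They prove the localization theorem, and compare their theory with Ayoub's for torsion coefficients prime to $p$. They also state a rigidity theorem modulo $p$ for all objects, which we do not use; see Remark~\ref{rmk:nonconstant}.

\item Le Bras \cite{LB18} studied the cohomology of period sheaves on overconvergent spaces by means of rigid motives. Our Lemma~\ref{lem:annuli} is a computation of the kind made there and in \cite{BMS18}. Our argument modulo $p$ adapts Scholze's proof of finiteness \cite{Sch13}, whose use of Frobenius modules is developed much further in \cite{Man22}.
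\end{enumerate}

The comparison theorem itself is known. What we add is the determination of the category in which it lives. We only work over the base $C$. We do not construct six operations, and we do not address the problems on reductive stabilizers and on Voevodsky motives mentioned in \cite{Mag26}.

\subsection{Outline}

Section~\ref{S:prelims} fixes the definitions. The proof then has four steps:
\begin{enumerate}
\item In Section~\ref{S:collapse} we express the inclusion of a relatively compact open subset of $\aff^N$ through a Pontryagin--Thom collapse and the function $x-y$. For discs, this reduces contractibility to a statement about the principal unit $1-y/x$. Over the complex numbers, the principal units map to $\Gm$ through the affine line by the exponential. Over $C$ this only becomes true after inverting the $p$-th power map.

\item In Section~\ref{S:invert} we deduce Theorem~\ref{thmX:B}(1).

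\item In Section~\ref{S:complete} we show that dualizable $\hat1$-modules are constant.

\item In Section~\ref{S:gluing} we show that $\BB_e$ is the $\aff^1$-localization of $\Q_p$, and we glue.
\end{enumerate}

\subsection{Notations and Conventions}
\begin{enumerate}
\item Categories are $\infty$-categories, and all operations are derived. Generation of a stable category allows colimits and shifts. We write $1$ for a monoidal unit.

\item A \emph{manifold} is a separated smooth $C$-analytic space in the sense of \cite{Ber93}. It has no boundary, and it is proper if and only if it is compact. A \emph{domain} is a compact strictly analytic domain in a manifold; its associated rigid space is quasi-compact.

\item $\aff^N$, $\proj^N$ and $\Gm$ denote analytic spaces. We write $\D_r$ and $\cD_r$ for the open and closed discs of radius $r$. Radii lie in $|C^\times|$.

\item A filtered diagram is \emph{essentially zero} if every term admits a null transition map to another term. Its colimit then vanishes.
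\end{enumerate}

\section{Preliminaries}\label{S:prelims}

\subsection{Sheaves on Manifolds}

Let $\Shv$ be the category of \'etale hypersheaves of spectra on manifolds. We write $[X]=\Sigma^\infty_+X$, $[X/Y]=\cofib([Y]\to[X])$, and $F^X=\iHom([X],F)$. For a compact subset $Z\subseteq X$ we set
\[ F(Z)=\varinjlim_{U\supseteq Z}F(U),\qquad F^Z=\varinjlim_{U\supseteq Z}F^U, \]
where $U$ runs through open neighbourhoods. Sections over the base point are written $F(C)$.

The \'etale cohomology of the germ $(X,Z)$ commutes with filtered colimits, and vanishes above a bound depending only on $\dim X$ \cite[\S\S2.5, 4.2, 4.3]{Ber93}. Hence Postnikov towers converge in $\Shv$, and the functors $F\mapsto F(Z)$ preserve colimits. They are jointly conservative. The map $|X\times X'|\to|X|\times|X'|$ is proper, so $F^Z(Z')=F(Z\times Z')$, where $Z\times Z'$ is the preimage of the product set. Thus $F\mapsto F^Z$ also preserves colimits.

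\begin{lem}\label{lem:tube}
Every point $x$ of a manifold has an open neighbourhood $U$ such that $U\times\D_1$ is isomorphic to an open subset of some $\aff^N$. Consequently $\Shv$ is generated by open subsets of affine spaces.
\end{lem}
\begin{proof}
Choose an \'etale map $e:U\to\aff^n$ near $x$. The local ring at $x$ has dense image in $\mathcal H(x)$, and being a primitive element is an open condition. So after shrinking $U$, there is a function $g$ whose value generates $\mathcal H(x)$ over $\mathcal H(e(x))$. The map
\[ U\times\aff^1\to\aff^{n+1},\qquad (u,v)\mapsto(e(u),g(u)+v) \]
is \'etale, with trivial residue extension at $(x,0)$. It is therefore a local isomorphism there \cite[Theorem 3.4.1]{Ber93}. Shrinking $U$ and rescaling $v$ proves the first claim. Every open subset of such a $U$ is a retract of an open subset of $\aff^{n+1}$, so the second claim follows by descent.
\end{proof}

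\subsection{Motivic Spectra}

Put $P=[\proj^1/\infty]$ and $\Omega_P=\iHom(P,-)$. A \emph{prespectrum} is a sequence $E_n\in\Shv$ with maps $E_n\to\Omega_PE_{n+1}$. The category $\SH$ consists of the prespectra whose terms are $\aff^1$-local and whose structure maps are equivalences. It is a localization of the category of prespectra, and it is the formal $\otimes$-inversion of $P$ in $\aff^1$-local sheaves \cite{Rob15}. Since $\proj^1$ is compact, $\Omega_P$ preserves colimits. Hence the map
\[ E\to\St E,\qquad(\St E)_n=\varinjlim_k\Omega_P^kE_{n+k}, \]
is the universal map to an $\Omega_P$-spectrum, and so becomes an equivalence in $\SH$.

Analytification is a symmetric monoidal left adjoint, so the usual algebraic identities hold in $\SH$. We use
\[ P\simeq[\aff^1/\Gm]\simeq[\Gm/1][1],\qquad [\proj^N/\proj^{N-1}]\simeq[\proj^N/(\proj^N\setminus0)]\simeq P^{\otimes N}. \]
We also use that the $p$-th power map acts on $[\Gm/1]$ as multiplication by $p$, since the Grothendieck--Witt ring of $C$ is $\Z$ \cite{Mor12}.

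Fix a compatible system $\epsilon=(1,\zeta_p,\dots)$ of primitive $p$-power roots of unity. Let $\kappa\in H^1(\Gm,\Z_p)$ be the resulting Kummer class, and let $\hat\Sph\in\Shv$ be the $p$-completion of the unit. Bachmann \cite{Bac21} constructs a lift of $\kappa$ to stable cohomotopy, and proves that it is a $p$-adic equivalence of \'etale motivic spectra over $\operatorname{Spec}C$. Its analytification is a map $\sigma:P\to\hat\Sph[2]$.

\begin{defn}
For an $\hat\Sph$-module $F$ in $\Shv$, let $\Theta F$ be the prespectrum $(F[2n])_n$ with structure maps given by $\sigma$. We call $F$ \emph{motivic} if $\Theta F$ lies in $\SH$.
\end{defn}

\begin{lem}\label{lem:theta}
The functor $\Theta$ identifies $p$-complete motivic sheaves with $p$-complete objects of $\SH$.
\end{lem}
\begin{proof}
Among $p$-complete $\aff^1$-local sheaves, inverting the maps $\sigma\otimes[X]$ makes $P$ invertible. Conversely, inverting $P$ makes $\sigma$ an equivalence by Bachmann's theorem. So the two constructions have the same universal property. The local objects for the first are the motivic sheaves, and the equivalence takes $E$ to $E_0$.
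\end{proof}

\subsection{Period Sheaves}

An abelian sheaf $\cG$ on the v-site of perfectoid spaces over $C$ defines an object $X\mapsto R\Gamma_v(X,\cG)$ of $\Shv$, again denoted $\cG$. This construction turns exact sequences into cofibre sequences. It preserves filtered colimits, since every compact subset of a manifold has a basis of neighbourhoods that are domains. It sends $\Z/p^n$ to the constant sheaf and $\Z_p$ to its $p$-completion \cite{Hub96,Sch17}.

Let $R=\cO_{C^\flat}$, with maximal ideal $\mm$, and let $\varpi=p^\flat$. We write $\hat\cO$ for the structure sheaf of the v-site, and set
\[ \bar\cO=\hat\cO^+/p=\cO^{\flat+}/\varpi,\qquad \cA_n=\mm\otimes_R\cO^{\flat+}/\varpi^n,\qquad \cK=\cO^\flat/\mm\cO^{\flat+}=\varinjlim_{\varpi}\cA_n. \]
For a compact interval $I\subset(0,\infty)$ with rational endpoints, let $\BB_I$ be the usual Banach algebra completion of $W(\cO^{\flat+})[1/p[\varpi]]$, and let $t=\log[\epsilon]$. The sheaves $\cA_n$ and $\BB_I$ are acyclic on affinoid perfectoid spaces. There are exact sequences
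\begin{gather}
0\to\F_p\to\cK\xrightarrow{\varphi-1}\cK\to0,\label{eq:AS}\\
0\to\BB_e\to\BB_{[1,p]}[1/t]\xrightarrow{\varphi-1}\BB_{[1,1]}[1/t]\to0.\label{eq:Be}
\end{gather}
Finally, the order of the pole along $t=0$ gives an exhaustive increasing filtration of $\BB_e$ with
\begin{equation}\label{eq:fil}
\operatorname{Fil}_0\BB_e=\Q_p,\qquad\operatorname{gr}_n\BB_e\cong\hat\cO\quad(n\geq1).
\end{equation}
These facts are in \cite[\S8]{Sch17} and \cite[\S II.2]{FS21}; the sheaf $\operatorname{Fil}_n\BB_e$ consists of the sections of $\cO(n)$ on the relative Fargues--Fontaine curve.

\section{Collapse Maps}\label{S:collapse}

Let $U\subseteq Z\subseteq U'\subseteq\aff^N$, with $U,U'$ open and $Z$ compact. By excision,
\[ Q_Z\coloneqq[\proj^N/(\proj^N\setminus Z)]\simeq[U'/(U'\setminus Z)]. \]
The projection from $[\proj^N/\proj^{N-1}]$, followed by the diagonal of $U'$, gives a map $\coev$. The function $(y,x)\mapsto x-y$ gives a map $\ev$:
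\[ \coev:P^{\otimes N}\to Q_Z\otimes[U'],\qquad\ev:[U]\otimes Q_Z\to P^{\otimes N}. \]
The next lemma is the classical Pontryagin--Thom argument, in the form familiar from Voevodsky's framed correspondences.

\begin{lem}\label{lem:collapse}
In $\SH$, the composite $(\ev\otimes1)(1\otimes\coev):[U]\otimes P^{\otimes N}\to P^{\otimes N}\otimes[U']$ is induced by the inclusion $U\to U'$.
\end{lem}
\begin{proof}
Let $\Delta\subseteq U\times\proj^N$ be the graph of the inclusion, and put $Y=U\times U'$. The composite is
\[ [U]\otimes[\proj^N/\proj^{N-1}]\to[U\times\proj^N/(U\times\proj^N\setminus\Delta)]\xleftarrow{\sim}[Y/(Y\setminus\Delta)]\xrightarrow{h_1}P^{\otimes N}\otimes[U'], \]
where $h_s(y,x)=(x-y,\ y+s(x-y))$. The locus in $Y\times\aff^1$ where $y+s(x-y)\in U'$ is open, and contains $\Delta\times\aff^1$ and $Y\times\{0,1\}$. By excision, $h$ is therefore an $\aff^1$-homotopy on $[Y/(Y\setminus\Delta)]$, and we may replace $h_1$ by $h_0$. The composite then becomes $(y,x)\mapsto(x-y,y)$ on all of $U\times\proj^N$. Translations preserve $\proj^{N-1}$, so $(x-sy,y)$ is a homotopy from this map to the inclusion.
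\end{proof}

These maps are compatible with enlarging $Z$. So for compact sets $U\subseteq Z\subseteq Z'\subseteq U'$, the map $[U]\otimes E\to[U']\otimes E$ factors as
\begin{equation}\label{eq:factor}
[U]\otimes E\to\iHom(Q_Z,P^{\otimes N}\otimes E)\to\iHom(Q_{Z'},P^{\otimes N}\otimes E)\to[U']\otimes E.
\end{equation}
This holds for $E$ in $\SH$, and equally in modules over any commutative algebra in $\SH$.

\subsection{Contracting Discs}

For $\delta\leq1$, write $G_\delta=1+\D_\delta\subseteq\Gm$.

\begin{lem}\label{lem:units}
The map $[G_\delta/1]\to[\Gm/1]$ is null in $\SH[1/p]$ for $\delta=1$, and null in $\Mod_{\F_p}(\SH)$ for $\delta=|p|^2$.
\end{lem}
\begin{proof}
Put $G=G_{|p|^2}$. The binomial series extracts $p$-th roots on $G$, so $G\to\Gm$ factors through the $p$-th power map $\pi$. This proves the second claim.

In $\SH[1/p]$ the map $\pi$ is an equivalence on $[\Gm/1]$, so the first map factors through $\varinjlim_\pi[G_1/1]$. We show that this colimit vanishes. The group $G_1$ is the increasing union of the $\pi$-stable open subgroups $\pi^{-j}(G)$. Each inclusion $G\subseteq\pi^{-j}(G)$ induces an equivalence on colimits along $\pi$. The logarithm identifies $(G,\pi)$ with $(\D_{|p|^2},p)$. Hence
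\[ \varinjlim_\pi[G_1]\simeq\varinjlim_\pi[G]\simeq\varinjlim_j[\D_{|p|^{2-j}}]\simeq[\aff^1]\simeq1.\qedhere \]
\end{proof}

\begin{prp}\label{prp:disc}\hfill
\begin{enumerate}
\item In $\SH[1/p]$ we have $[\D_1]\simeq1$.
\item In $\Mod_{\F_p}(\SH)$ the map $[\D_{|p|^3}/0]\to[\D_1/0]$ is null.
\end{enumerate}
\end{prp}
\begin{proof}
Take $U=\D_r$, $Z=\cD_{r'}$ and $U'=\D_1$ with $r<r'<1$. In case (1) let $r$ be arbitrary and $\delta=1$. In case (2) let $r=|p|^3$, $r'=|p|$ and $\delta=|p|^2$. Let $z:U\to U$ be the zero map. We claim that $\ev\simeq\ev\circ(z\otimes1)$.

The boundary map $[\aff^1/\Gm]\to[\Gm][1]$ is split injective. After composing with it, our two maps factor through the boundary map of $[U]\otimes Q_Z$. So it suffices to compare the maps
\[ [U\times(U'\setminus Z)]\to[\Gm] \]
given by $x-y$ and by $x$. The first is the composite
\[ [U\times(U'\setminus Z)]\xrightarrow{(x,\,1-y/x)}[\Gm]\otimes[G_\delta]\to[\Gm]\otimes[\Gm]\to[\Gm]. \]
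By Lemma~\ref{lem:units} we may replace $G_\delta\to\Gm$ by the constant map $1$, which gives the second. This proves the claim.

By Lemma~\ref{lem:collapse}, it follows that $[\D_r/0]\to[\D_1/0]$ is null. This proves (2). In case (1), rescaling shows that $[\D_1/0]=\varinjlim_{r<1}[\D_r/0]$ is the colimit of an essentially zero diagram.
\end{proof}

\subsection{Proper Manifolds}

A map $M\to M'$ is \emph{trace class} if it comes from a map $1\to M^\vee\otimes M'$, where $M^\vee=\iHom(M,1)$. Such maps form a two-sided ideal. The following is the Cartan--Serre argument, as formulated in \cite{CS22}.

\begin{prp}\label{prp:proper}
If $X$ is a proper manifold, then $[X]$ is dualizable in $\SH$.
\end{prp}
\begin{proof}
Put $\Psi(M)=\cofib(M^\vee\otimes[X]\to\iHom(M,[X]))$, with boundary map $\partial_M$. We must show that $\Psi([X])=0$.

A trace-class map $f:M\to M'$ gives a map $\iHom(M',[X])\to M^\vee\otimes[X]$ making both triangles of the naturality square commute up to homotopy. Hence $\Psi(f)$ factors through $\partial_{M'}$, and $\partial_M\Psi(f)=0$. It follows that $\Psi$ kills any composite of two trace-class maps.

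For compact $Z\subseteq X$, put $\Psi(Z)=\varinjlim_{U\supseteq Z}\Psi([U])$. Suppose that $Z$ lies in a neighbourhood as in Lemma~\ref{lem:tube}. If $U$ is relatively compact in $U'$ inside this neighbourhood, then $U\to U'$ factors through $U\times\D_{|p|}\to U'\times\D_1$, which is trace class by Lemma~\ref{lem:collapse}. So the diagram defining $\Psi(Z)$ is essentially zero. Passing to the colimit in Mayer--Vietoris squares gives
\[ \Psi(Z\cup Z')\simeq\Psi(Z)\times_{\Psi(Z\cap Z')}\Psi(Z'). \]
Since $X$ is a finite union of such small compact sets, we conclude by induction on their number.
\end{proof}

\section{Inverting \texorpdfstring{$p$}{p}}\label{S:invert}

Let $\Shv^\rig$ be the category of \'etale hypersheaves of spectra on smooth rigid spaces over $C$. The category $\Rig$ is obtained from it by contracting $\cD_1$, inverting $P$, and inverting $p$ \cite[\S2.1]{AGV22}. Passing from a manifold to its rigid space gives a symmetric monoidal functor $\iota^*:\Shv\to\Shv^\rig$, whose right adjoint $\iota_*$ is restriction. Both $\aff^1$ and $\D_1$ are increasing unions of closed discs, so they become contractible in $\Rig$.

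\begin{thm}\label{thm:ayoub}
The induced functor $\iota^*:\SH[1/p]\to\Rig$ is an equivalence.
\end{thm}

We prove this at the end of the section. First we record some properties of the target.

Sections over a quasi-compact separated rigid space commute with colimits in $\Shv^\rig$, by finiteness of cohomological dimension \cite[\S2.4]{AGV22}. This has three consequences:
\begin{itemize}
\item The unit of $\Rig$ is compact, and colimits in $\Rig$ are computed termwise in $\Shv^\rig$.
\item The functor $\iota_*$ preserves colimits, both on sheaves and as a functor $\Rig\to\SH[1/p]$. It also commutes with $\Omega_P$.
\item The localization of a rigid prespectrum $E$ is
\begin{equation}\label{eq:loc}
LE=\St\bigl(\,|E^{\Delta^\bullet}|\,\bigr)[1/p],\qquad\Delta^n\cong\cD_1^n.
\end{equation}
\end{itemize}

\begin{lem}\label{lem:gen}
The category $\Rig$ is generated by the objects $[Y]\otimes P^{\otimes m}$, for $Y$ smooth projective and $m\in\Z$.
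\end{lem}
\begin{proof}
Let $E$ be right orthogonal to these objects and their shifts. For $\ell\neq p$, global sections identify the $\ell$-complete objects with $\ell$-complete spectra \cite[Theorem 2.10.3]{AGV22}. So $E/\ell=0$, and $E$ is rational. With rational coefficients the statement is \cite[Th\'eor\`eme 2.5.35]{Ayo15}, combined with the equivalence between motives with and without transfers \cite{Vez17}.
\end{proof}

Recall that an \'etale sheaf of sets on rigid spaces is \emph{overconvergent} if its specialization maps between geometric stalks are bijective.

\begin{lem}\label{lem:oc}
Let $S$ be an overconvergent sheaf of sets, and put $F=\Sigma^\infty_+S\in\Shv^\rig$. Then $\iota_*F\simeq\Sigma^\infty_+\iota_*S$. Moreover, $\iota_*F\to\iota_*(F^{\cD_1^n})$ becomes an equivalence after contracting open discs.
\end{lem}
\begin{proof}
The homotopy sheaves of $F$ are overconvergent. Overconvergent sheaves are equivalent to \'etale sheaves on the Berkovich space, compatibly with cohomology \cite[Theorem 8.3.5]{Hub96}. This gives the first claim. It also shows that for a domain $W$, the spectrum $F(W)$ is the colimit of the sections over open neighbourhoods of $W$ \cite[\S4.3]{Ber93}. Apply this to the domains $W\times\cD_1^n$. Writing $F'=\iota_*F$, we obtain
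\[ \iota_*(F^{\cD_1^n})\simeq\varinjlim_{r\to1^+}(F')^{\D_r^n}. \]
Split $(F')^{\D_r^n}=F'\oplus F'_r$ using the origin. For $1<r'<r$, scalar multiplication gives a map $[\D_{r/r'}]\otimes F'_r\to F'_{r'}$. It restricts to the transition map at $1$, and to zero at $0$. So $(F'_r)_r$ becomes essentially zero once open discs are contracted.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ayoub}]
By Lemma~\ref{lem:gen}, it suffices to show that $\iota^*$ is fully faithful. Since $\iota_*$ preserves colimits, we may check on generators that the unit map is an equivalence.

Consider the open sets $U\subseteq\aff^N$ that are stable under translation by some polydisc $\D_r^N$. They are closed under finite intersections. They form a basis, because polynomials are Lipschitz on bounded sets. By Lemma~\ref{lem:tube}, the objects $M=[U]\otimes P^{\otimes-m}$, for such $U$ and $m\geq0$, generate.

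On each of the two sites, form the quotient sheaves $\bar U=U/\D_r^N$ and $\bar{\mathbb G}_m=\Gm/G_1$. At a geometric point with completed residue field $K$, their stalks are $U(K)/\D_r^N(K)$ and $K^\times/G_1(K)$, because the local ring has dense image in $K$. These sets depend only on the real absolute value of $K$. So the rigid versions are overconvergent, and restrict to the analytic versions.

On each site, define a prespectrum by $E_n=0$ for $n<m$ and
\[ E_n=[\bar U]\otimes[\bar{\mathbb G}_m/1]^{\otimes(n-m)}[n-m]\qquad(n\geq m). \]
Its structure maps come from $P\to[\aff^1/\Gm]\to[\bar{\mathbb G}_m/1][1]$. Call these prespectra $E^{\mathrm{an}}$ and $E^\rig$. The maps $U\to\bar U$ and $\Gm\to\bar{\mathbb G}_m$ are torsors under open polydiscs, so they become equivalences once open discs are contracted. Hence $\iota^*M\simeq LE^\rig$. By Proposition~\ref{prp:disc}(1), the map $M\to E^{\mathrm{an}}$ is also an equivalence in $\SH[1/p]$.

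Each $E_n^\rig$ is a shift of a retract of a sheaf as in Lemma~\ref{lem:oc}, so $\iota_*E^\rig\simeq E^{\mathrm{an}}$. By the same lemma and \eqref{eq:loc}, the map $\iota_*E^\rig\to\iota_*LE^\rig$ is an equivalence in $\SH[1/p]$. The unit map is the composite of the equivalences $M\to E^{\mathrm{an}}\to\iota_*LE^\rig$.
\end{proof}

Together with Proposition~\ref{prp:disc}, this proves Theorem~\ref{thmX:B}(1).

\section{Completing at \texorpdfstring{$p$}{p}}\label{S:complete}

The goal of this section is the following:

\begin{prp}\label{prp:complete}
We have $\hat1\simeq\Theta\hat\Sph$, and the category of dualizable $\hat1$-modules is $\Perf(\Sph_p)$.
\end{prp}

\subsection{Annuli}

Let $A_j=\{|p|^{2j}\leq|x|\leq|p|^{-2j}\}\subseteq\Gm$ for $j\geq0$.

\begin{lem}\label{lem:annuli}
Let $T$ be affinoid perfectoid over $C$, and let $\cG$ be $\cA_1$ or $\BB_I[1/t]$. There are decompositions
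\[ H^*(A_j\times T,\cG)=\cG(T)\oplus\cG(T)\kappa\oplus N_j, \]
compatible with restriction, such that $N_{j+1}\to N_j$ is zero.
\end{lem}
\begin{proof}
Extracting all $p$-power roots of $x$ gives an affinoid perfectoid $\Z_p$-torsor over $A_j\times T$. A generator $\gamma$ acts by $\gamma x^\flat=\epsilon x^\flat$. For $m\in\Z[1/p]$ put $e_m=\varpi^{2j|m|}(x^\flat)^m$, where $|m|$ is the real absolute value. The sections of $\cA_1$ and $\BB_I$ on the torsor are
\[ \bigoplus_m\cA_1(T)e_m\qquad\text{and}\qquad\widehat{\bigoplus_m}\ \BB_I(T)[e_m]. \]
The cohomology of $A_j\times T$ is computed by $\gamma-1$ on these modules. On the $m$-th summand this is multiplication by $c_m=\epsilon^m-1$, respectively $[\epsilon]^m-1$. Restriction from $A_{j+1}$ to $A_j$ is multiplication by $d_m=\varpi^{2|m|}$, respectively $[\varpi]^{2|m|}$. The summand $m=0$ gives the first two terms, and we let $N_j$ come from the others.

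Consider $\cA_1$, and normalize the valuation by $v(\varpi)=1$. If $m$ is a nonzero integer, then $d_m$ acts as zero. If $m$ has denominator $p^k$ with $k\geq1$, then
\[ v(c_m)=\frac{p}{(p-1)p^k}\leq\frac2{p^k}\leq v(d_m). \]
So the elements $d_m/c_m$ give a nullhomotopy of the restriction map.

For $\BB_I$, we show that the elements $td_m/c_m$, for $m\neq0$, form a bounded subset of $\BB_I(C)$. They then give a nullhomotopy of $t$ times the restriction map, which suffices. We have
\[ t=([\epsilon]-1)\prod_{i\geq1}q_i,\qquad q_i=\frac{[\epsilon]^{p^i}-1}{p([\epsilon]^{p^{i-1}}-1)},\qquad q_i\to1. \]
Let $k$ be the $p$-adic valuation of $m$. Then $c_m$ is a unit of $W(R)$ times $[\epsilon]^{p^k}-1$. If $k\leq0$, this divides $[\epsilon]-1$ in $W(R)$, so $t/c_m$ is uniformly bounded. If $k>0$, then $t/c_m$ is a unit of $W(R)$ times $p^{-k}\prod_{i>k}q_i$. Its norm grows at most polynomially in $|m|\geq p^k$, while that of $d_m$ decays exponentially.
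\end{proof}

\begin{cor}\label{cor:motivic}
The sheaves $\cA_1$ and $\BB_e$ are motivic.
\end{cor}
\begin{proof}
By \eqref{eq:Be} it suffices to treat the sheaves $\cG$ of Lemma~\ref{lem:annuli}. By v-descent we may work over an affinoid perfectoid $T$.

Let $B\subseteq B'$ be the closed discs about $1$ of radii $|p|^3$ and $|p|^{-2}$, so that $B\subseteq A_0\subseteq A_1\subseteq B'$. The classes in $\cG(T)\kappa$ vanish on $B\times T$. For $\cA_1$, this is because $x$ has a $p$-th root on $B$. For $\BB_I[1/t]$, it is because $\log[x^\flat]$ converges on the torsor over $B$ and satisfies $(\gamma-1)\log[x^\flat]=t$. So restriction from $B'\times T$ to $B\times T$ is zero on cohomology modulo $\cG(T)$. Rescaling and passing to the limit gives $R\Gamma(\aff^1\times T,\cG)\simeq\cG(T)$.

Passing to the limit over $j$ in Lemma~\ref{lem:annuli} gives $H^*(\Gm\times T,\cG)=\cG(T)\oplus\cG(T)\kappa$. As $\cG$ is $\aff^1$-local, this says that $\sigma:\cG\to\Omega_P\cG[2]$ is an equivalence.
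\end{proof}

\subsection{Coefficients Modulo \texorpdfstring{$p$}{p}}

Let $\cE=\Mod_{\F_p}(\SH)$. By Lemma~\ref{lem:theta}, this is the category of motivic $\F_p$-modules in $\Shv$, and $P\simeq1[2]$ in $\cE$. In this subsection, unadorned tensor products are formed in $\cE$.

\begin{lem}\label{lem:colimits}
The category $\cE$ is closed under colimits of $\F_p$-modules in $\Shv$. It contains $\cA_n$, $\cK$ and $\F_p$. In particular, its unit is the constant sheaf $\F_p$, and is compact.
\end{lem}
\begin{proof}
It suffices to treat direct sums. For $F\in\cE$, Proposition~\ref{prp:disc}(2) shows that $F^{\cD_{r'}}/F\to F^{\cD_r}/F$ is null whenever $r'\geq|p|^{-4}r$. This property passes to direct sums, since $F\mapsto F^{\cD_r}$ preserves them. It implies $\aff^1$-invariance, since $F^{\aff^1}=\varprojlim_rF^{\cD_r}$. The condition on $\sigma$ passes to sums because $\Omega_P$ preserves them. The remaining claims follow from Corollary~\ref{cor:motivic} and \eqref{eq:AS}, as $\cA_n$ is an iterated extension of copies of $\cA_1$.
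\end{proof}

Let $\bar\cO'$ be the localization of $\bar\cO$ in $\cE$. It is a commutative algebra acting on $\cA_1$. For $F\in\cE$, put $V(F)=(F\otimes\cA_1)(C)$. This is a complex of $R/\varpi$-modules with $\mm\otimes_RV(F)\simeq V(F)$.

\begin{lem}\label{lem:kunneth}
For every $F\in\cE$, the map $V(F)\otimes_{R/\varpi}\bar\cO\to F\otimes\cA_1$ is an equivalence in $\Shv$.
\end{lem}
\begin{proof}
For an $\bar\cO$-module $N$ in $\Shv$, let $\Phi(N)$ be the cofibre of $N(C)\otimes_{R/\varpi}\bar\cO\to N$. The functor $\Phi$ preserves colimits.

For domains $W$ and $W'$, the map
\[ R\Gamma(W,\cA_1)\otimes_{R/\varpi}R\Gamma(W',\bar\cO)\to R\Gamma(W\times W',\cA_1) \]
is an equivalence. Indeed, by Mayer--Vietoris we may assume that both domains have toric charts. They then carry affinoid perfectoid torsors under powers of $\Z_p$, and cohomology is almost computed by Koszul complexes \cite[\S5]{Sch13}. For affinoid perfectoid $T$ and $T'$, the module $\bar\cO(T\times T')$ is almost the tensor product of the flat modules $\hat\cO^+(T)/p$ and $\hat\cO^+(T')/p$. Tensoring with $\mm$ gives the claim. It follows that $\Phi$ kills the sheaf $\cA_1^W:X\mapsto R\Gamma(W\times X,\cA_1)$.

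Now let $U$ be relatively compact in an open set $U'\subseteq\aff^N$. Choose compact sets $U\subseteq Z\subseteq Z'\subseteq U'$ with $Z$ in the interior of $Z'$. There is a domain $W$ with $\proj^N\setminus Z'\subseteq W\subseteq\proj^N\setminus Z$. For $E=\cA_1$, the middle map of \eqref{eq:factor} then factors $\bar\cO$-linearly through
\[ \fib\bigl(\cA_1^{\proj^N}\to\cA_1^W\bigr)[2N]. \]
So $\Phi$ sends $[U]\otimes\cA_1\to[U']\otimes\cA_1$ to a null map. Exhausting $U'$ by relatively compact open subsets, we find that $\Phi([U']\otimes\cA_1)=0$. By Lemmas~\ref{lem:tube} and \ref{lem:colimits}, we get $\Phi(F\otimes\cA_1)=0$ for all $F$.
\end{proof}

We now use \cite[Lemma 2.12]{Sch13}, which says the following. Let $M_n$ be $R/\varpi^n$-modules, with $M_1$ almost finitely generated. Suppose given maps $a_n:M_{n+1}\to M_n$ and $b_n:M_n\to M_{n+1}$ with $a_nb_n=\varpi$, such that $M_1\to M_{n+1}\to M_n$ is exact in the middle. Suppose also given compatible Frobenius-semilinear isomorphisms $M_n\cong M_{pn}$. Then this system is almost isomorphic to $((R/\varpi^n)^r)_n$ for some $r\geq0$, with its projections, multiplications by $\varpi$, and coordinatewise Frobenius.

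\begin{lem}\label{lem:constant}
Every dualizable object $F$ of $\cE$ is a finite sum of shifts of $\F_p$.
\end{lem}
\begin{proof}
Since the unit is compact, so is $F$. Write $V=V(F)$ as a filtered colimit of perfect complexes $V_\alpha$ over $R/\varpi$. By Lemma~\ref{lem:kunneth},
\[ F\otimes\cA_1\simeq\varinjlim_\alpha V_\alpha\otimes_{R/\varpi}\cA_1. \]
Let $c\in\mm$. Multiplication by $c$ on $F\otimes\cA_1$ factors through the compact $\bar\cO'$-module $F\otimes\bar\cO'$, hence through one term of this colimit. So multiplication by $c$ on $V$ factors through some $V_\alpha$. As $R/\varpi$ is coherent, each $H^i(V)$ is almost finitely generated. Moreover $c$ kills $H^i(V)$ for all but finitely many $i$.

Apply Scholze's lemma to $M_n=H^i((F\otimes\cA_n)(C))$. The maps come from the exact sequences $0\to\cA_1\to\cA_{n+1}\to\cA_n\to0$, multiplication by $\varpi$, and Frobenius. Since $M_n=\mm\otimes_RM_n$, we get $M_n\cong(\mm/\varpi^n\mm)^{r_i}$. Taking $v(c)<1$ shows that almost all $r_i$ vanish. In the colimit,
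\[ H^i((F\otimes\cK)(C))\cong(C^\flat/\mm)^{r_i}, \]
with coordinatewise Frobenius. On $C^\flat/\mm$, the map $\varphi-1$ is surjective with kernel $\F_p$. So \eqref{eq:AS} gives $H^i(F(C))\cong\F_p^{r_i}$.

Thus $F(C)$ is perfect. Replacing $F$ by the cofibre of the map from the constant sheaf on $F(C)$, we may assume that $F(C)=0$. Then all $r_i$ vanish, so $V=0$, and $F\otimes\cA_1=0$ by Lemma~\ref{lem:kunneth}. Hence $F\otimes\cK=0$, and $F=0$ by \eqref{eq:AS}.
\end{proof}

\begin{rmk}\label{rmk:nonconstant}
Some finiteness hypothesis is needed here, because $\cA_1\in\cE$ is not constant. For $0<v(c)<1$, its section $cx$ over $\D_1$ is nonzero but vanishes at the origin.
\end{rmk}

\begin{proof}[Proof of Proposition~\ref{prp:complete}]
Put $S_n=(\tau_{\leq n}\Sph)/p^{n+1}$, so that $S_0=\F_p$. Both $S_n$ and $J_n=\fib(S_n\to\F_p)$ are finite extensions of spectra $\F_p[j]$ with $j\geq0$. So the constant sheaves $S_n$ are motivic, by Lemma~\ref{lem:colimits}. Their limit is $\hat\Sph$, because Postnikov towers converge. Hence $\hat\Sph$ is motivic, and Lemma~\ref{lem:theta} gives
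\[ \hat1\simeq\Theta\hat\Sph\simeq\varprojlim_n\hat1\otimes S_n. \]
In particular $\End(\hat1)=\Sph_p$, so $\Perf(\Sph_p)$ embeds fully faithfully in dualizable $\hat1$-modules.

Let $M$ be a dualizable $\hat1$-module. Tensoring with $M$ over $\hat1$ preserves limits, so $M\simeq\varprojlim M\otimes S_n$. By Lemma~\ref{lem:constant}, $M\otimes\F_p$ is a sum of $r$ shifts of the unit of $\cE$. We induct on $r$. If $r=0$, then $M=0$. Otherwise let $k$ be the lowest shift. The spectra $(M\otimes J_n)(C)$ are $k$-connective with finite homotopy groups, so their limit is $k$-connective. Hence $\pi_kM(C)\to\pi_k(M\otimes\F_p)(C)$ is surjective. A lift of a nonzero class is a map $\hat1[k]\to M$, and the inductive hypothesis applies to its cofibre.
\end{proof}

\section{Gluing}\label{S:gluing}

\subsection{The Period Ring}

\begin{prp}\label{prp:Be}
The map of algebras $\Q_p\to\BB_e$ in $\Shv$ is an $\aff^1$-localization, and $\hat1[1/p]\simeq\Theta\BB_e$ in $\SH$.
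\end{prp}
\begin{proof}
The coordinate of $\aff^1$ is a homotopy between the sections $0$ and $1$ of the algebra $\hat\cO$. Since $\aff^1$-localization is symmetric monoidal, it kills $\hat\cO$. By \eqref{eq:fil} it also kills $\BB_e/\Q_p$. As $\BB_e$ is local by Corollary~\ref{cor:motivic}, this proves the first claim.

The constant sheaf on $\tau_{\geq1}\Sph_{(p)}$ is $p$-complete, because each of its Postnikov truncations is killed by a power of $p$. So it is the fibre of $\hat\Sph\to\Z_p$, and therefore $\hat\Sph[1/p]\simeq\Q_p$ in $\Shv$. By Proposition~\ref{prp:complete}, $\hat1[1/p]$ is then the localization of the prespectrum $\Theta\Q_p$. The map $\Theta\Q_p\to\Theta\BB_e$ is a termwise $\aff^1$-equivalence, and its target lies in $\SH$ by Corollary~\ref{cor:motivic}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmX:B}(2)]
By Proposition~\ref{prp:Be}, the algebra map from $\Q_p$ to the zeroth term of $\hat1[1/p]$ identifies this term with the algebra $\BB_e$. So $\hat1[1/p]$ represents $R\Gamma(-,\BB_e)$, and its endomorphism ring as a module over itself is $\BB_e(C)=B_e$.

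Its modules may be formed in $\SH[1/p]\simeq\Rig$. So their unit is compact. By Lemma~\ref{lem:gen}, they are generated by the objects $[Y]\otimes P^{\otimes m}\otimes\hat1[1/p]$ with $Y$ smooth projective. By Propositions~\ref{prp:proper} and \ref{prp:complete}, these lie in the thick subcategory generated by $\hat1[1/p]$. Thus the unit is a compact generator, which gives a symmetric monoidal equivalence $\Mod_{\hat1[1/p]}\simeq D(B_e)$.
\end{proof}

We define the realization $\rho$ to be the composite
\[ \Rig\simeq\SH[1/p]\xrightarrow{-\otimes\hat1}\Mod_{\hat1[1/p]}\simeq D(B_e). \]

\subsection{Proof of the Main Theorem}

\begin{proof}[Proof of Theorem~\ref{thmX:main}]
Consider the symmetric monoidal functor
\[ \SH\to\SH[1/p]\times_{\Mod_{\hat1[1/p]}}\Mod_{\hat1}. \]
Its right adjoint sends a triple $(N,M,\ N\otimes\hat1\simeq M[1/p])$ to $N\times_{M[1/p]}M$. This pullback is $N$ after inverting $p$, and is $M/p$ modulo $p$. Also $1/p\simeq\hat1/p$, where these symbols denote the cofibres of multiplication by $p$. So the unit and counit of the adjunction are equivalences both after inverting $p$ and modulo $p$. Hence the functor is an equivalence.

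An object of a limit of symmetric monoidal categories is dualizable exactly when its components are. The Cartesian square now follows from Theorem~\ref{thmX:B} and Proposition~\ref{prp:complete}.

If $X$ is a proper manifold, then $[X]$ is dualizable by Proposition~\ref{prp:proper}. The dual of its component in $\Perf(\Sph_p)$ is $\map([X],\hat1)=R\Gamma_\et(X,\hat\Sph)$. The dual of $\rho[X]$ is $R\Gamma(X,\BB_e)$. By Proposition~\ref{prp:Be}, the gluing equivalence is dual to the map induced by $\hat\Sph\to\Z_p\to\BB_e$.
\end{proof}

\begin{cor}
Let $X,Y$ be proper manifolds, with components $\Lambda_X,\Lambda_Y\in\Perf(\Sph_p)$. There is a fibre sequence
\[ \map_{\SH}([X],[Y])\to\map_{\Rig}([X],[Y])\oplus\map_{\Sph_p}(\Lambda_X,\Lambda_Y)\to\map_{\Sph_p}(\Lambda_X,\Lambda_Y)\otimes_{\Sph_p}B_e. \]
\end{cor}

\begin{exa}
The unit of $\Rig$ has endomorphisms $\Sph[1/p]$. This follows modulo $\ell$ from \cite[Theorem 2.10.3]{AGV22}, and rationally from the cancellation theorem of \cite[\S2.5]{Ayo15}. Taking $X$ and $Y$ to be the point, we obtain
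\[ \operatorname{Ext}^1_{\SH}(1,1)\cong B_e/\Q_p\cong B_{\mathrm{dR}}/B_{\mathrm{dR}}^+. \]
So $p$-adic periods already appear among the self-extensions of the analytic motivic sphere.
\end{exa}

\end{document}
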